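\documentclass[10pt,reqno]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,parskip}
\usepackage[colorlinks]{hyperref}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\MM}{\mathfrak{M}}
\newcommand{\la}{\lambda}
\newcommand{\eps}{\varepsilon}
\newcommand{\bn}{\mathbf{n}}
\newcommand{\ba}{\mathbf{a}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\hgt}{\operatorname{ht}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\Ad}{\operatorname{Ad}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}{Corollary}[thm]
\newtheorem*{remark}{Remark}
\numberwithin{equation}{section}

\title{Uniform Power Saving for $\sum\la_f(Q(n))e(\alpha n)$ via Unipotent Flows}
\author{Claude}
\date{Autonomous unpublished manuscript}

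\begin{document}
\maketitle

\section*{Abstract}

Let $Q\in\Z[x]$ be an irreducible quadratic polynomial, and let $f$ be a holomorphic or Maass newform which is not induced from the splitting field of $Q$. We prove that $\sum_{n\leq X}\la_f(|Q(n)|)e(\alpha n)\ll X^{1-\delta}$ for some $\delta>0$, uniformly in $\alpha\in\R$. For the remaining cusp forms, and for the divisor function, we obtain a power saving on the minor arcs. This extends to arbitrary frequencies the power savings of Hooley, Blomer and Templier--Tsimerman at $\alpha=0$. The proof combines quadratic base change with the effective equidistribution theorem of Lindenstrauss, Mohammadi and Wang.

\section{Introduction and Statement of Results}

Bounds for additive twists are the basic input for solving additive problems with an arithmetic sequence. For the normalized Hecke eigenvalues $\la_f(n)$ of a cusp form, the bound $\sum_{n\leq X}\la_f(n)e(\alpha n)\ll X^{1/2+\eps}$, uniform in $\alpha$, goes back to Wilton \cite{Wi}. For the eigenvalues along an irreducible quadratic polynomial $Q$, the corresponding problem is to find some $\delta>0$ such that
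\begin{align}\label{Goal}
\sup_{\alpha\in\R}\Bigg|\sum_{n\leq X}\la_f(|Q(n)|)e(\alpha n)\Bigg|\ll X^{1-\delta+\eps}.
\end{align}
When $f$ is holomorphic, Deligne's bound gives \eqref{Goal} with $\delta=0$.

These sums are the non-split analogues of shifted convolution sums. Their untwisted versions appear in moments of Rankin--Selberg $L$-functions over class group characters \cite{Te}. A uniform bound such as \eqref{Goal} is what one needs to restrict $n$ to a sumset or to a Beatty sequence.

In 1963, Hooley \cite{Ho} evaluated the sum of the divisor function over $n^2+h$ with a power saving error term, and Sarnak \cite{Sa} later related such sums to Maass forms of half-integral weight. In 2008, Blomer \cite{Bl} showed for monic $Q$ and holomorphic $f$ of weight at least $4$ that
\begin{align*}
\sum_{n\leq X}\la_f(Q(n))=c_{f,Q}X+O\big(X^{6/7+\eps}\big).
\end{align*}
Templier \cite{Te} and Templier--Tsimerman \cite{TT} obtained uniformity in the discriminant, and the latter paper covers general cuspidal representations. All of this concerns the frequency $\alpha=0$. For arbitrary $\alpha$, the only estimates known to us discard the oscillation and bound $\sum|\la_f(|Q(n)|)|$ by a sieve, as in \cite{Na} and \cite{CY}. This saves at most a small power of $\log X$.

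In this paper we establish \eqref{Goal} for every irreducible $Q$ and every newform not induced from the splitting field of $Q$. Some such hypothesis is needed, since dihedral forms can have a main term of size $X$ \cite{TT}. For the excluded forms and for Eisenstein series, we prove an inequality of Weyl type.

\subsection{Reformulation as a Horocycle Integral}

Let $Q(x)=ax^2+bx+c\in\Z[x]$ be irreducible over $\Q$, with discriminant $D$. We may take $a>0$. Put $K=\Q(\sqrt D)$, with ring of integers $\OO$ and quadratic character $\chi_K$, and put
\begin{align*}
K_\infty=K\otimes\R=\R\oplus\R\sqrt D,\qquad G=\SL_2(K_\infty),\qquad H=\SL_2(\R)\subset G.
\end{align*}
Thus $G$ is $\SL_2(\C)$, or it is $\SL_2(\R)\times\SL_2(\R)$ with $H$ embedded diagonally. For $z\in K_\infty$ and $y>0$, write
\begin{align*}
\bn(z)=\begin{pmatrix}1&z\\0&1\end{pmatrix},\qquad \ba(y)=\begin{pmatrix}y^{1/2}&0\\0&y^{-1/2}\end{pmatrix}.
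\end{align*}

We will write the sum in \eqref{Goal} as the integral of a fixed automorphic function on $G$ along the curve
\begin{align*}
\beta\mapsto\bn(\beta+\alpha\sqrt D)\ba(1/X).
\end{align*}
The advantage of this form is that $\alpha$ only determines the starting point of a horocycle. A deep theorem of Lindenstrauss, Mohammadi and Wang \cite{LMW} says that such a horocycle equidistributes at a polynomial rate, unless it starts very close to a periodic $H$-orbit of small volume. We show that this exception forces $\alpha$ onto a major arc.

It is classical that restricting a Hilbert modular form to the diagonal produces sums over values of a quadratic polynomial; see for instance \cite{Za}. Our use of the Kirillov model follows Blomer--Harcos \cite{BH} and Venkatesh \cite{Ve}. The theorem of \cite{LMW} has been applied to a different arithmetic problem by Forni, Kanigowski and Radziwi\l\l\ \cite{FKR}.

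\subsection{Additive Twists}

Let $\pi$ be either a cuspidal automorphic representation of $\GL_2$ over $\Q$ with central character of finite order, or $\chi_1\boxplus\chi_2$ for primitive Dirichlet characters $\chi_1,\chi_2$. Write $L(s,\pi)=\sum\la(n)n^{-s}$. This includes $\la=\la_f$ for a newform $f$ of any level, the divisor function $\la=\tau$, and $\la=r_2/4$, where $r_2$ counts representations as a sum of two squares. We say that we are in the \emph{cuspidal case} if $\pi$ is cuspidal and $\pi\not\cong\pi\otimes\chi_K$.

Fix $V\in C_c^\infty((1/2,2))$ such that $\sum_{j\geq0}V(x/2^j)=1$ for $x\geq1$, and define
\begin{align}\label{SDef}
S(\alpha,X)=\sum_n\la(|Q(n)|)e(\alpha n)V\Big(\frac nX\Big).
\end{align}
The next lemma is proved in Section \ref{SetupSection}. The height function $\hgt$ is defined in Section \ref{HeightSection}.

\begin{lemma}\label{SetupLemma}
There exist an integer $M\geq3$, a positive multiple $P$ of $2aM$, and a smooth function $\phi$ on $\Gamma\backslash G$, where $\Gamma$ is the principal congruence subgroup of $\SL_2(\OO)$ of level $M$, with the following properties.
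\begin{enumerate}
\item The function $\phi$ and each of its derivatives is $O(\hgt\cdot\log(2+\hgt))$. In the cuspidal case they are bounded.
\item We have $\int_{\Gamma\backslash G}\phi=0$.
\item For all $\alpha\in\R$ and $X\geq1$,
\begin{align*}
S(\alpha,X)=Xe\Big(-\frac{b\alpha}{2a}\Big)I(\alpha,X)+O\big(X^{1/4}\big),
\end{align*}
where
\begin{align}\label{IDef}
I(\alpha,X)=\frac1P\int_0^P\phi\big(\bn(\beta+\alpha\sqrt D)\ba(1/X)\big)e\Big(-\frac{\beta}{2a}\Big)d\beta.
\end{align}
\end{enumerate}
\end{lemma}

It remains to find cancellation in $I(\alpha,X)$. We do this in Sections \ref{AnalysisSection} and \ref{FinalSection}, and arrive at our main theorem.

\begin{thm}\label{mainthm}
Let $\pi$ and $Q$ be as above. There exists $\delta=\delta(\pi,Q)>0$ with the following properties. If $(r,q)=1$ and $|\alpha-r/q|\leq q^{-2}$, then for any $\eps>0$,
\begin{align}\label{WeylBound}
\sum_{n\leq X}\la(|Q(n)|)e(\alpha n)\ll_{\pi,Q,\eps}X^{1+\eps}\Big(\frac1q+\frac qX\Big)^\delta.
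\end{align}
In the cuspidal case we have, uniformly in $\alpha\in\R$,
\begin{align}\label{UniformBound}
\sum_{n\leq X}\la(|Q(n)|)e(\alpha n)\ll_{\pi,Q}X^{1-\delta}.
\end{align}
\end{thm}

The exponent $\delta$ depends on the constants in \cite{LMW}, and we do not obtain a numerical value for it. Two consequences are deduced in Section \ref{CorSection}. Recall that an irrational $\gamma$ has finite type if $\|k\gamma\|\gg k^{-\varkappa}$ for some $\varkappa\geq1$ and all integers $k\geq1$.

\begin{cor}\label{maincor}
Let $\pi$, $Q$ and $\delta$ be as above.
\begin{enumerate}
\item In the cuspidal case, for any complex numbers $x_m,y_n$,
\begin{align*}
\sum_{m,n\leq X}x_my_n\la(|Q(m+n)|)\ll X^{1-\delta}\|x\|_2\|y\|_2.
\end{align*}
In particular, the sum of $\la(|Q(p_1+p_2)|)$ over primes $p_1,p_2\leq X$ is $O(X^{2-\delta})$.
\item Suppose that $|\la|\leq\tau$, and let $\gamma>1$ be irrational of finite type. Then there exists $\delta'>0$ such that
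\begin{align*}
\sum_{n\leq X}\la(|Q(\lfloor\gamma n\rfloor)|)=\frac1\gamma\sum_{m\leq\gamma X}\la(|Q(m)|)+O_\gamma\big(X^{1-\delta'}\big).
\end{align*}
\end{enumerate}
\end{cor}

\section{Notations}

Implied constants may depend on $\pi,Q,V$ and $\eps$, but never on $\alpha$ or $X$. The value of $\eps>0$ may change from line to line. We assume that $X$ is large, as we may.

\begin{center}
\renewcommand{\arraystretch}{1.3}
\begin{tabular}{ll}
\textbf{Symbol}&\textbf{Meaning}\\
$e(x)$&$e^{2\pi ix}$\\
$\|x\|$&Distance from $x\in\R$ to the nearest integer\\
$A\asymp B$&$A\ll B\ll A$\\
$u(z),\ v(z)$&The real coordinates of $z=u+v\sqrt D\in K_\infty$\\
$\bar z,\ N(z),\ |z|$&$u-v\sqrt D$, \ $z\bar z$, \ and $(u^2+v^2)^{1/2}$\\
$\MM(R,X)$&The set of $\alpha\in\R$ with $\|q\alpha\|\leq R/X$ for some integer $1\leq q\leq R$
\end{tabular}
\end{center}

We will use $|zz'|\ll|z||z'|$ and $2Dv(\OO)\subset\Z$. Derivatives on $\Gamma\backslash G$ are taken with respect to right translation, and distances come from a fixed left invariant Riemannian metric on $G$. By Dirichlet's theorem, $\MM(R,X)=\R$ when $R\geq X^{1/2}$.

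\section{Sketch of Proof of Theorem \ref{mainthm} in a Model Case}

This section is only a guide to the proof. Take $f$ of full level and $Q(n)=n^2+1$.

The usual first step would be to detect $m=n^2+1$ with additive characters. Square root cancellation in both the $m$-sum and the $n$-sum gives $X^{3/2}$. A Kloosterman refinement, or the delta method of \cite{DFI}, saves another $X^{1/2}$, which only recovers the trivial bound. When $\alpha=0$ one goes further by summing Sali\'e sums over their modulus $k$. For general $\alpha$, the arguments of these sums involve the integer nearest to $\alpha k$, so the Kuznetsov formula does not apply directly.

Instead we lift $f$ to a form $F$ on hyperbolic $3$-space. Roughly,
\begin{align*}
F(\beta+i\alpha,y)=y\sum_{n,h}\la_F(n+ih)W(|n+ih|y)e(n\alpha+h\beta),
\end{align*}
and $\la_F(n+i)=\la_f(n^2+1)$. Now the only equation to detect is $h=1$, and we get
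\begin{align*}
S(\alpha,X)\approx X\int_0^1F(\beta+i\alpha,1/X)e(-\beta)d\beta.
\end{align*}
Since $F$ is bounded, any polynomial decay of the integral proves the theorem.

If the horocycle equidistributes, the integral is small because $F$ has mean zero. Otherwise its starting point is close to a periodic $H$-orbit of small volume. The horocycle through that point is closed. Following it many times produces too many sheets of the periodic orbit, unless the orbit lies over a vertical plane $\operatorname{Im}z=\alpha'$. The volume bound then makes $\alpha'$ a rational number with small denominator $q$. In this case we restrict $F$ to the plane, which gives a function on a congruence quotient of $H$ of level $O(q^2)$. The integral is a nonzero Fourier coefficient of this function, so it is small by the spectral gap.

For the divisor function, $F$ is an Eisenstein series and is unbounded. We then also need to control the time that the horocycle spends high in the cusps. On the minor arcs this reduces to counting the $m$ for which $\|m\alpha\|$ is small.

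\section{Preliminaries}

\subsection{Base Change and Kirillov Models}\label{BCSection}

By \cite{KS} we have
\begin{align}\label{KSBound}
\la(n)\ll n^{7/64+\eps}.
\end{align}
Let $\Pi$ be the base change of $\pi$ to $K$ \cite{La}. Its central character has finite order. It is unramified above every prime where $\pi$ is unramified, and both of its components above a split prime $p$ are isomorphic to $\pi_p$. The representation $\Pi$ is cuspidal exactly in the cuspidal case. Otherwise $\Pi=\mu_1\boxplus\mu_2$ for unitary Hecke characters of $K$, and $|\la|\leq\tau$.

We realize $\Pi$ on a space of smooth automorphic forms. In the non-cuspidal case these are Eisenstein series on the unitary axis. If $\mu_1=\mu_2$, the Eisenstein series vanish there, and we use their first derivatives in the spectral parameter; see \cite{GJ}.

Let $\psi$ be the standard additive character of $\mathbb A_\Q/\Q$ composed with $x\mapsto\operatorname{Tr}(x/(2\sqrt D))$. It is unramified outside $2D$, and $\psi_\infty(z)=e(v(z))$. For a prime $p$ put $K_p=K\otimes\Q_p$. Let $\mathcal K_p$ be the tensor product of the Kirillov models of $\Pi$ at the places above $p$, viewed as a space of functions on $K_p^\times$. Define $\mathcal K_\infty$ in the same way, using smooth vectors. We need the following standard facts \cite{JL}, \cite{JS}, \cite{Ca}.
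\begin{itemize}
\item The Kirillov model at any place contains all smooth compactly supported functions on the multiplicative group, and is stable under dilations.
\item The Kirillov model of $\pi_p$ contains the newvector
\begin{align}\label{Newvector}
k_p(x)=\mathbf 1_{\Z_p}(x)\,|x|_p^{1/2}\la\big(p^{\operatorname{ord}_px}\big).
\end{align}
\item If $\Pi$ and $\psi$ are unramified at a place, the normalized spherical vector is supported on the integers and equals $1$ on the units. Above a split prime it is \eqref{Newvector}.
\end{itemize}

Suppose that $w_\infty\in\mathcal K_\infty$ and $w_p\in\mathcal K_p$, with $w_p$ normalized spherical for almost all $p$. Let $\phi$ be the restriction to $G$ of the corresponding automorphic form. It is invariant under a principal congruence subgroup $\Gamma$ of some level $M\geq3$, which depends only on the $w_p$. For $z\in K_\infty$ and $y>0$ we have
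\begin{align}\label{Expansion}
\phi(\bn(z)\ba(y))=\phi_0(y)+\sum_{\xi\in K^\times}w_\infty(\xi y)\prod_pw_p(\xi)\cdot e(v(\xi z)),
\end{align}
and the product over $p$ is supported in a fractional ideal.

\subsection{The Height Function}\label{HeightSection}

For $g\in G$ define
\begin{align*}
\hgt(g)=\max_{0\neq(\mu,\nu)\in\OO^2}|(\mu,\nu)g|^{-2},
\end{align*}
with the Euclidean norm on $K_\infty^2$. This is a function on $\Gamma\backslash G$. In each cusp it is comparable to $y$ if $K$ is imaginary, and to $(y_1y_2)^{1/2}$ if $K$ is real. By reduction theory, $\{\hgt\leq Y\}$ is compact and
\begin{align}\label{CuspVolume}
\vol\{\hgt>Y\}\ll Y^{-2}.
\end{align}
An automorphic form differs from its constant term by a rapidly decreasing function in each cusp. The constant terms of the Eisenstein series above are $O(\hgt\cdot\log(2+\hgt))$. Since $\Pi$ is stable under differentiation, every $\phi$ as in \eqref{Expansion} satisfies part (1) of Lemma \ref{SetupLemma}.

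For $Y\geq1$, let $\chi_Y$ be the convolution of the indicator function of $\{\hgt\leq2Y\}$ with a fixed nonnegative bump function on $G$ of mass $1$ and sufficiently small support. Then $0\leq\chi_Y\leq1$, we have $\chi_Y=1$ on $\{\hgt\leq Y\}$ and $\chi_Y=0$ on $\{\hgt>4Y\}$, and each derivative of $\chi_Y$ is bounded independently of $Y$.

\subsection{Effective Equidistribution}

The following is \cite[Thm 1.1]{LMW}, written for $\Gamma\backslash G$ in place of $G/\Gamma$. The lower bound on $R$ there depends on $x_0$ only through the injectivity radius, so it is uniform on compact sets.

\begin{lemma}[Lindenstrauss--Mohammadi--Wang]\label{LMWLemma}
Let $\Gamma$ be an arithmetic lattice in $G$, let $\mathrm m$ be the invariant probability measure on $\Gamma\backslash G$, and let $\Omega\subset\Gamma\backslash G$ be compact. There exist $A\geq1$, $\kappa>0$, $R_0\geq1$ and a Sobolev norm $\mathcal S$ such that for all $x_0\in\Omega$, $R\geq R_0$ and $X\geq R^A$, at least one of the following holds.
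\begin{enumerate}
\item For every $F\in C_c^\infty(\Gamma\backslash G)$,
\begin{align*}
\Bigg|\int_0^1F\big(x_0\bn(t)\ba(1/X)\big)dt-\int F\,d\mathrm m\Bigg|\leq\mathcal S(F)R^{-\kappa}.
\end{align*}
\item There exists $x\in\Gamma\backslash G$ such that $xH$ is periodic, $\vol(xH)\leq R$, and $d(x,x_0)\leq R^A(\log X)^AX^{-1}$.
\end{enumerate}
\end{lemma}

We always take for $\Omega$ the compact torus $\{\Gamma\bn(z):z\in K_\infty\}$. Since $\mathcal S$ has fixed order, there exists $B\geq1$ such that
\begin{align}\label{SobolevBound}
\mathcal S(\phi\chi_Y)\ll Y^B.
\end{align}

\section{Setup: Proof of Lemma \ref{SetupLemma}}\label{SetupSection}

Put $\theta=-(b+\sqrt D)/(2a)$, so that $Q(t)=aN(t-\theta)$. We first construct $w_p\in\mathcal K_p$ such that
\begin{align}\label{LocalGoal}
w_p(t-\theta)=\mathbf 1_{\Z_p}(t)\,k_p(Q(t))\qquad\text{for all }t\in\Q_p\text{ with }Q(t)\neq0.
\end{align}

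Suppose that $p\nmid2aD$ and that $\pi_p$ is unramified. We take the normalized spherical vector. Here $\OO\otimes\Z_p=\Z_p[\theta]$. Hence $t-\theta$ is integral exactly when $t\in\Z_p$, and then it is not divisible by $p$. If $p$ is inert, then $t-\theta$ and $Q(t)$ are units. If $p$ is split, then one component of $t-\theta$ is a unit and the other has the same valuation as $Q(t)$. In both cases \eqref{LocalGoal} holds.

For the finitely many remaining primes we use the following observation. Let $g$ be a locally constant function on $\Q_p$ whose support is compact and contains no root of $Q$. For $j$ large, the function
\begin{align}\label{Extension}
t-\theta+s\sqrt D\longmapsto g(t)\mathbf 1_{p^j\Z_p}(s)\qquad(t,s\in\Q_p)
\end{align}
belongs to $C_c^\infty(K_p^\times)\subset\mathcal K_p$. If $K_p$ is a field, then $Q$ has no root in $\Q_p$, and we apply this with $g$ equal to the right side of \eqref{LocalGoal}.

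If $K_p=\Q_p\times\Q_p$, write $\theta=(\theta_1,\theta_2)$, where $\theta_1\neq\theta_2$. When $\theta_1\in\Z_p$, consider for large $j$ the function
\begin{align*}
(x_1,x_2)\longmapsto k_p\big(a(\theta_1-\theta_2)x_1\big)\mathbf 1_{p^j\Z_p}(x_1)\cdot\mathbf 1_{\theta_1-\theta_2+p^j\Z_p}(x_2).
\end{align*}
Its first factor differs from a dilate of $k_p$ by an element of $C_c^\infty(\Q_p^\times)$, and its second factor lies in $C_c^\infty(\Q_p^\times)$. So it belongs to $\mathcal K_p$. At the point $t-\theta$ it equals $k_p(Q(t))$ if $t\in\theta_1+p^j\Z_p$, and vanishes otherwise. We treat $\theta_2$ in the same way when $\theta_2\in\Z_p$. After subtracting these pieces from the right side of \eqref{LocalGoal}, we are left with a function to which \eqref{Extension} applies. This completes the construction of $w_p$.

By \eqref{LocalGoal} and the product formula, for $t\in\Q$ we have
\begin{align}\label{FinitePart}
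\prod_pw_p(t-\theta)=\mathbf 1_\Z(t)\frac{\la(|Q(t)|)}{|Q(t)|^{1/2}}.
\end{align}

At infinity, choose $w'\in C_c^\infty(K_\infty^\times)$, a pure tensor if $K$ is real, whose restriction to $\R^\times$ is $\sqrt a\,V/(2\pi i)$. Let $\phi'$ be the function on $\Gamma\backslash G$ attached to $w'$ and the $w_p$, and define
\begin{align*}
\phi(g)=\frac{d}{ds}\Big|_{s=0}\phi'\big(g\,\bn(s\sqrt D)\big).
\end{align*}
Part (1) of the lemma holds for both $\phi'$ and $\phi$ by Section \ref{HeightSection}. In view of \eqref{CuspVolume}, we may differentiate $\int\phi'(g\bn(s\sqrt D))dg$ under the integral sign. This integral does not depend on $s$, which proves part (2).

The element $\bn(s\sqrt D)$ acts on $\mathcal K_\infty$ as multiplication by $e(su(\xi))$. Hence $\phi$ corresponds to $w_\infty(\xi)=2\pi iu(\xi)w'(\xi)$, and $w_\infty(t)=\sqrt a\,tV(t)$ for real $t$.

Choose a positive multiple $P$ of $2aM$ such that $v(\xi)\in P^{-1}\Z$ for every $\xi$ occurring in \eqref{Expansion}. We have
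\begin{align*}
v\big(\xi(\beta+\alpha\sqrt D)\big)=u(\xi)\alpha+v(\xi)\beta.
\end{align*}
So the integral \eqref{IDef} removes the constant term and retains exactly the $\xi$ with $v(\xi)=1/(2a)$. These are the elements $t-\theta$ with $t\in\Q$, and $u(t-\theta)=t+b/(2a)$. Thus \eqref{FinitePart} gives
\begin{align*}
I(\alpha,X)=e\Big(\frac{b\alpha}{2a}\Big)\sum_{n\in\Z}\frac{\la(|Q(n)|)}{|Q(n)|^{1/2}}w_\infty\Big(\frac{n-\theta}X\Big)e(\alpha n).
\end{align*}
Only $|n|\asymp X$ contribute, and for such $n$,
\begin{align*}
\frac{X}{|Q(n)|^{1/2}}w_\infty\Big(\frac{n-\theta}X\Big)=V\Big(\frac nX\Big)+O\Big(\frac1X\Big).
\end{align*}
By \eqref{KSBound}, the error terms contribute $O(X^{7/32+\eps})$ to $XI(\alpha,X)$. This proves part (3).

\section{Analysis of \texorpdfstring{$I(\alpha,X)$}{I(alpha,X)}}\label{AnalysisSection}

\subsection{Trivial Bound}

In the cuspidal case $\phi$ is bounded, and in the other case $|\la|\leq\tau$. Using Lemma \ref{SetupLemma} in the first case and \eqref{SDef} in the second, we get
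\begin{align}\label{TrivialBound}
S(\alpha,X)\ll X^{1+\eps}.
\end{align}

\subsection{Removal of the Additive Character}

Define the moving average
\begin{align*}
J(\beta)=\int_0^1\phi\big(\bn(\beta+\alpha\sqrt D)\bn(t)\ba(1/X)\big)dt.
\end{align*}
The integrand in \eqref{IDef} has period $P$, so a change of variable gives
\begin{align*}
\frac1P\int_0^PJ(\beta)e\Big(-\frac\beta{2a}\Big)d\beta=I(\alpha,X)\int_0^1e\Big(\frac t{2a}\Big)dt.
\end{align*}
Since $0<1/(2a)\leq1/2$, the last integral has absolute value at least $2/\pi$. Therefore
\begin{align}\label{MovingAverage}
I(\alpha,X)\ll\sup_{\beta\in\R}|J(\beta)|.
\end{align}
Each $J(\beta)$ is an average of the kind considered in Lemma \ref{LMWLemma}, with starting point in $\Omega$.

\subsection{Periodic Orbits}

We now turn the second alternative of Lemma \ref{LMWLemma} into a statement about $\alpha$.

\begin{lemma}\label{PeriodicLemma}
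There exists $c_0>0$ with the following property. Let $x_0=\Gamma\bn(\beta+\alpha\sqrt D)$, $R\geq1$ and $0<\eta\leq c_0R^{-2}$. Suppose that $xH$ is periodic, $\vol(xH)\leq R$ and $d(x,x_0)\leq\eta$. Then there exist integers $r,q$ with $1\leq q\ll R$ and $|\alpha-r/q|\ll\eta$.
\end{lemma}

\begin{proof}
\textbf{Step 1}: The position of the orbit.

Let $\mathfrak h=\mathfrak{sl}_2(\R)$. The Lie algebra of $G$ is $\mathfrak h\oplus\sqrt D\,\mathfrak h$, and both summands are stable under $\Ad(H)$. Since $\Omega$ is compact, there exist fixed neighbourhoods $\mathcal B$ of $0$ in $\sqrt D\,\mathfrak h$ and $\mathcal B_H$ of $1$ in $H$ such that
\begin{align}\label{Injective}
\mathcal B\times\mathcal B_H\to\Gamma\backslash G,\qquad(\omega,h)\mapsto x_0\exp(\omega)h
\end{align}
is injective for every $x_0\in\Omega$. After moving $x$ within its $H$-orbit, we may write $x=x_0\exp(\omega)$, where $\omega\in\sqrt D\,\mathfrak h$ has norm $O(\eta)$.

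For $k\in M\Z$, the matrix $\bn(k)$ lies in $\Gamma\cap H$ and commutes with $\bn(\beta+\alpha\sqrt D)$. Hence $x_0\bn(k)=x_0$, and
\begin{align*}
x\bn(-k)=x_0\exp(\omega_k),\qquad\omega_k=\Ad(\bn(k))\omega.
\end{align*}
The norm of $\omega_k$ is $O((1+k^2)\eta)$, so $\omega_k\in\mathcal B$ for $\gg\eta^{-1/2}$ values of $k\in M\Z$.

The map $k\mapsto\omega_k$ is a polynomial of degree at most $2$. If it is not constant, it takes each value at most twice. By \eqref{Injective}, the orbit $xH$ then contains $\gg\eta^{-1/2}$ disjoint sets $x_0\exp(\omega_k)\mathcal B_H$, each of volume $\vol(\mathcal B_H)$. This gives $R\gg\eta^{-1/2}\geq c_0^{-1/2}R$, which is impossible if $c_0$ is small enough.

So $\omega$ is fixed by $\Ad(\bn(\R))$, and is therefore strictly upper triangular. As $\bn(\beta)\in H$, we conclude that
\begin{align*}
xH=\Gamma\bn(z)H,\qquad z=\alpha'\sqrt D,\qquad|\alpha-\alpha'|\ll\eta.
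\end{align*}

\textbf{Step 2}: The denominator of $\alpha'$.

The group $\Lambda=H\cap\bn(-z)\Gamma\bn(z)$ is a lattice in $H$ of covolume at most $R$. For $h=(h_{ij})\in\Lambda$,
\begin{align}\label{Conjugation}
\bn(z)h\bn(-z)=\begin{pmatrix}h_{11}+h_{21}z&h_{12}+(h_{22}-h_{11})z-h_{21}z^2\\h_{21}&h_{22}-h_{21}z\end{pmatrix}
\end{align}
belongs to $\Gamma$. The first column shows that $h_{21}\in\OO\cap\R=\Z$ and $2Dh_{21}\alpha'\in\Z$. A lattice in $H$ cannot consist of upper triangular matrices, so $\alpha'$ is rational. Write $\alpha'=r/q$ in lowest terms. Then every $h\in\Lambda$ has either $h_{21}=0$ or $|h_{21}|\geq q/(2|D|)$.

If $h_{21}=0$, then $h_{11}$ and $h_{22}$ are units of $\Z$ congruent to $1$ modulo $M$, and hence $h\in\bn(M\Z)$. If $h_{21}\neq0$, then $\operatorname{Im}(h\zeta)\leq(h_{21}^2\operatorname{Im}\zeta)^{-1}$ for $\zeta$ in the upper half plane. It follows that no two points of the region
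\begin{align*}
0\leq\operatorname{Re}\zeta<M,\qquad\operatorname{Im}\zeta>2|D|/q
\end{align*}
are equivalent under $\Lambda$. This region has hyperbolic area $Mq/(2|D|)$, so $q\ll R$.
\end{proof}

\subsection{Excursions into the Cusps}

\begin{lemma}\label{TailLemma}
Let $R,Y\geq1$ and $\alpha\notin\MM(R,X)$. In any interval of length $1$, the set of $\beta$ such that
\begin{align}\label{High}
\hgt\big(\bn(\beta+\alpha\sqrt D)\ba(1/X)\big)\geq Y
\end{align}
has measure
\begin{align*}
\ll\frac{X^\eps}Y\Big(\frac1Y+\frac1R\Big).
\end{align*}
This set is empty unless $Y\ll X$.
\end{lemma}

\begin{proof}
Write $z=\beta+\alpha\sqrt D$. If \eqref{High} holds, there is a nonzero $(\mu,\nu)\in\OO^2$ with
\begin{align}\label{ShortVector}
|\mu|\leq(X/Y)^{1/2},\qquad|\mu z+\nu|\leq(XY)^{-1/2}.
\end{align}
As $X$ is large, the second condition forces $\mu\neq0$. The first then gives $Y\ll X$.

Write $\mu=g\mu_1$, where $g$ is a positive integer and $\mu_1\in\OO$ is not divisible by any integer greater than $1$. Multiplying $\mu z+\nu$ by $2D\bar\mu_1$ and taking the $v$-coordinate, we get
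\begin{align}\label{Dioph}
|2DgN(\mu_1)\alpha+k|\ll|\mu_1|(XY)^{-1/2}\ll\frac1Y,\qquad k=2Dv(\nu\bar\mu_1)\in\Z.
\end{align}

Fix $\mu$. By \eqref{Dioph} there are $O(1)$ possible values of $k$. Two values of $\nu$ with the same $k$ differ by an element of $\Q\mu_1\cap\OO=\Z\mu_1$. As $\beta$ runs over an interval of length $1$, all possible $\nu$ lie within $O(|\mu|)$ of one another. So there are $O(g)$ possible values of $\nu$. For each of them, \eqref{ShortVector} confines $\beta$ to an interval of length $O(|\mu|^{-1}(XY)^{-1/2})$. Thus $\mu$ accounts for a set of measure $O(|\mu_1|^{-1}(XY)^{-1/2})$.

We split into $O(\log^2X)$ dyadic ranges $g\asymp E$, $|\mu_1|\asymp C$, where $EC\ll(X/Y)^{1/2}$. By \eqref{Dioph}, the integer $m=|2DgN(\mu_1)|$ satisfies
\begin{align*}
1\leq m\ll EC^2,\qquad\|m\alpha\|\ll\Delta:=C(XY)^{-1/2}\ll\frac1Y.
\end{align*}
Each $m$ comes from $O(X^\eps)$ pairs $(g,\mu_1)$. Indeed, there are $O(X^\eps)$ choices for $g$ and for the ideal $(\mu_1)$, and each ideal has $O(\log X)$ generators with $|\mu_1|\leq X$. By Lemma \ref{CountingLemma}, the dyadic range contributes
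\begin{align*}
\ll\frac{X^\eps}{C(XY)^{1/2}}\Big(EC^2\Delta+\frac{EC^2}R+\frac{\Delta X}R\Big)\ll\frac{X^\eps}Y\Big(\frac1Y+\frac1R\Big).
\end{align*}
Summing over the ranges proves the lemma.
\end{proof}

\section{Final Bound: Finishing the Proof of Theorem \ref{mainthm}}\label{FinalSection}

\subsection{First Case: Minor Arcs}

We show that there exists $\delta_0>0$ such that
\begin{align}\label{MinorBound}
S(\alpha,X)\ll X^{1+\eps}R^{-\delta_0}\qquad\text{for all }R\geq1\text{ and }\alpha\notin\MM(R,X).
\end{align}
By \eqref{TrivialBound} we may assume that $R\geq X^\eps$. We also have $R<X^{1/2}$, since $\MM(R,X)\neq\R$.

Apply Lemma \ref{LMWLemma} at $x_0=\Gamma\bn(\beta+\alpha\sqrt D)$, with $R_1=R^{1/(2A+4)}$ in place of $R$. Suppose that the second alternative holds. Since $R_1^{A+2}=R^{1/2}\leq X^{1/4}$, the quantity $\eta=R_1^A(\log X)^AX^{-1}$ is at most $c_0R_1^{-2}$. Lemma \ref{PeriodicLemma} then gives an integer $q$ with
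\begin{align*}
1\leq q\ll R_1,\qquad\|q\alpha\|\ll R_1^{A+1}(\log X)^AX^{-1}.
\end{align*}
For large $X$ this implies $\alpha\in\MM(R,X)$, a contradiction. So the first alternative holds for every $\beta$.

Let $Y\geq1$ and write $\phi=\phi\chi_Y+\phi(1-\chi_Y)$. By parts (1) and (2) of Lemma \ref{SetupLemma} and by \eqref{CuspVolume},
\begin{align*}
\int\phi\chi_Y\,d\mathrm m=-\int\phi(1-\chi_Y)\,d\mathrm m\ll Y^{-1/2}.
\end{align*}
Together with \eqref{SobolevBound}, this shows that $\phi\chi_Y$ contributes $O(Y^BR_1^{-\kappa}+Y^{-1/2})$ to $J(\beta)$. By Lemma \ref{TailLemma}, the function $\phi(1-\chi_Y)$ contributes
\begin{align*}
\ll\sum_{\substack{Y'=2^jY\ll X\\j\geq0}}Y'\log X\cdot\frac{X^\eps}{Y'}\Big(\frac1{Y'}+\frac1R\Big)\ll X^\eps\Big(\frac1Y+\frac1R\Big).
\end{align*}
We choose $Y=R_1^{\kappa/(B+1)}$. Then \eqref{MovingAverage} gives $I(\alpha,X)\ll X^\eps(Y^{-1/2}+R^{-1})$. Hence \eqref{MinorBound} follows from Lemma \ref{SetupLemma}, with
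\begin{align*}
\delta_0=\min\Big\{1,\frac{\kappa}{4(A+2)(B+1)}\Big\}.
\end{align*}

\subsection{Second Case: Major Arcs}

Here we assume that we are in the cuspidal case, and that $\alpha\in\MM(R,X)$. Write $\alpha=r/q+\sigma/X$ with $1\leq q\leq R$ and $|\sigma|\leq R$. Define a function on $H$ by
\begin{align*}
\Phi(h)=\phi\big(\bn(r\sqrt D/q)\,h\,\bn(\sigma\sqrt D)\big).
\end{align*}
Since $\ba(1/X)\bn(\sigma\sqrt D)=\bn(\sigma\sqrt D/X)\ba(1/X)$, we have
\begin{align*}
\phi\big(\bn(\beta+\alpha\sqrt D)\ba(1/X)\big)=\Phi\big(\bn(\beta)\ba(1/X)\big).
\end{align*}
The identity \eqref{Conjugation} with $z=r\sqrt D/q$ shows that $\Phi$ is left invariant under the principal congruence subgroup of $\SL_2(\Z)$ of level $Mq^2$. The function $\phi$ and its first derivatives are bounded, and $\Ad(\bn(-\sigma\sqrt D))$ has norm $O(1+\sigma^2)$. Hence $\Phi$ and its first derivatives are $O(R^2)$.

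Fix $U_0\in C_c^\infty(\R)$ with $\sum_{k\in\Z}U_0(\beta+kP)=1/P$, and put $U(\beta)=U_0(\beta)e(-\beta/(2a))$. By periodicity, $\int_\R U=0$ and
\begin{align*}
I(\alpha,X)=\int_\R\Phi\big(\bn(\beta)\ba(1/X)\big)U(\beta)d\beta.
\end{align*}
Lemma \ref{HorocycleLemma} bounds this by $O(R^2q^3X^{-1/15})$. Therefore
\begin{align}\label{MajorBound}
S(\alpha,X)\ll R^5X^{14/15}\qquad\text{for }\alpha\in\MM(R,X).
\end{align}

\subsection{Combining the Bounds and Conclusion}

Write $T(\alpha,X)=\sum_{n\leq X}\la(|Q(n)|)e(\alpha n)$. We insert the partition of unity given by $V$. In the piece weighted by $V(n/Z)$, we detect the condition $n\leq X$ by
\begin{align*}
\int_{-1/2}^{1/2}\sum_{1\leq m\leq\min\{X,2Z\}}e((n-m)t)dt.
\end{align*}
This gives
\begin{align}\label{Completion}
T(\alpha,X)\ll\sum_{Z=2^j\leq2X}\int_{-1/2}^{1/2}|S(\alpha+t,Z)|\min\{Z,|t|^{-1}\}dt.
\end{align}

Case 1: In the cuspidal case, take $R=Z^{1/100}$ in \eqref{MinorBound} and \eqref{MajorBound}. For every $\alpha\in\R$ we get
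\begin{align*}
S(\alpha,Z)\ll Z^{1-\delta_0/100+\eps}+Z^{1-1/60}.
\end{align*}
Now \eqref{Completion} gives \eqref{UniformBound} with $\delta=\delta_0/200$. This also implies \eqref{WeylBound}, because $1/q+q/X\geq X^{-1/2}$.

Case 2: In the non-cuspidal case we have $|\la|\leq\tau$. Let $r,q$ be as in \eqref{WeylBound} and put $R=\frac14\min\{q,X/q\}$. We may assume that $R$ is large, since \eqref{WeylBound} is trivial otherwise. The terms with $Z\leq XR^{-1/2}$ contribute $O(X^{1+\eps}R^{-1/2})$ to \eqref{Completion}, so let $Z>XR^{-1/2}$.

For $1\leq q'\leq R$, we have
\begin{align*}
\|q'\alpha\|\geq\frac1q-\frac{q'}{q^2}\geq\frac1{2q}\geq\frac{2R}X\geq\frac{2R^{1/2}}Z.
\end{align*}
If moreover $q'\leq R^{1/8}$ and $|t|\leq R^{1/4}/Z$, then
\begin{align*}
\|q'(\alpha+t)\|\geq\frac{2R^{1/2}-R^{3/8}}Z>\frac{R^{1/8}}Z.
\end{align*}
Thus $\alpha+t\notin\MM(R^{1/8},Z)$, and by \eqref{MinorBound} these $t$ contribute $O(Z^{1+\eps}R^{-\delta_0/8})$. By Cauchy--Schwarz and Parseval's identity, the remaining $t$ contribute
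\begin{align*}
\ll\Big(\sum_{n\leq2Z}\tau(|Q(n)|)^2\Big)^{1/2}\Big(\frac Z{R^{1/4}}\Big)^{1/2}\ll Z^{1+\eps}R^{-1/8}.
\end{align*}
Hence $T(\alpha,X)\ll X^{1+\eps}R^{-\delta_0/8}$, which is \eqref{WeylBound}. Theorem \ref{mainthm} is now proved.

\section{Proof of Corollary \ref{maincor}}\label{CorSection}

For part (1), orthogonality gives
\begin{align*}
\sum_{m,n\leq X}x_my_n\la(|Q(m+n)|)=\int_0^1T(\alpha,2X)\sum_{m\leq X}x_me(-\alpha m)\sum_{n\leq X}y_ne(-\alpha n)\,d\alpha.
\end{align*}
The claim follows from \eqref{UniformBound}, Cauchy--Schwarz and Parseval's identity.

For part (2), note that $1/\gamma$ also has finite type, say $\|k/\gamma\|\gg k^{-\varkappa}$ with $\varkappa\geq1$. A positive integer $m$ is of the form $\lfloor\gamma n\rfloor$ exactly when $\{-m/\gamma\}<1/\gamma$, and $n$ is then unique. Up to an error $O(X^\eps)$, the sum in question is therefore the sum of $\la(|Q(m)|)$ over such $m\leq\gamma X$.

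Put $L=\lfloor X^{1/(4\varkappa)}\rfloor$. By Vaaler's approximation \cite{Va},
\begin{align*}
\Big|\mathbf 1_{\{x\}<1/\gamma}-\frac1\gamma-\sum_{1\leq|h|\leq L}c_he(hx)\Big|\leq\sum_{|h|\leq L}c_h'e(hx),
\end{align*}
where $c_h\ll1/|h|$ and $c_h'\ll1/L$. We take $x=-m/\gamma$. Since $|\la|\leq\tau$, summing the geometric series on the right shows that the error in this approximation contributes $O(X^\eps(X/L+L^\varkappa))$.

For $1\leq|h|\leq L$, Dirichlet's theorem gives a reduced fraction $r/q$ with $q\leq X^{1/2}$ and $|qh/\gamma-r|\leq X^{-1/2}$. Then $(qL)^\varkappa\gg X^{1/2}$, so $q\gg L$. By \eqref{WeylBound},
\begin{align*}
T(-h/\gamma,\gamma X)\ll X^{1+\eps}L^{-\delta}.
\end{align*}
Summing over $h$ with the weights $c_h$ proves part (2).

\appendix

\section{Horocycles on Congruence Quotients}

Let $\Gamma(N)$ be the principal congruence subgroup of $\SL_2(\Z)$ of level $N$. We fix a Haar measure on $H$, so that $\Gamma(N)\backslash H$ has volume $O(N^3)$. Let $\|F\|_{2,1}$ be the sum of the $L^2$-norms of $F$ and its first derivatives. Selberg's bound $3/16$ \cite{Se} and the decay of matrix coefficients (see \cite{CHH} and \cite[\S 9.1]{Ve}) give
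\begin{align}\label{Mixing}
\int_{\Gamma(N)\backslash H}F_1(h\ba(y))F_2(h)dh\ll y^{1/5}\|F_1\|_{2,1}\|F_2\|_{2,1}
\end{align}
whenever $0<y\leq1$ and $\int F_2=0$, with an absolute implied constant. We combine this with Margulis's thickening argument, as in \cite{EM}.

\begin{lemma}\label{HorocycleLemma}
Fix $U\in C_c^\infty(\R)$ with $\int_\R U=0$. Let $\Phi$ be a smooth function on $\Gamma(N)\backslash H$ such that $\Phi$ and its first derivatives are bounded by $L$. Then for $0<y\leq1$,
\begin{align*}
\int_\R\Phi(\bn(\beta)\ba(y))U(\beta)d\beta\ll_ULN^{3/2}y^{1/15}.
\end{align*}
\end{lemma}

\begin{proof}
Let $H^-$ be the group of lower triangular matrices in $H$ with positive diagonal entries. On the open set $\bn(\R)H^-$, the Haar measure of $H$ is $d\beta\,d\ell$, where $d\ell$ is a right Haar measure on $H^-$. For $0<\eta\leq1$, choose a smooth $\rho\geq0$ on $H^-$ of mass $1$, supported within distance $\eta$ of the identity, with $\rho\ll\eta^{-2}$ and with first derivatives $O(\eta^{-3})$. Define
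\begin{align*}
\Psi_0(\bn(\beta)\ell)=U(\beta)\rho(\ell),\qquad\Psi(h)=\sum_{\gamma\in\Gamma(N)}\Psi_0(\gamma h),
\end{align*}
where $\Psi_0$ is extended by zero to $H$. The support of $\Psi_0$ has measure $O(\eta^2)$ and lies in a fixed compact set. Since $\Gamma(N)\subset\SL_2(\Z)$, the sum has $O(1)$ nonzero terms at each point. Thus $\int\Psi=0$ and $\|\Psi\|_{2,1}\ll\eta^{-2}$.

Unfolding, we get
\begin{align*}
\int_{\Gamma(N)\backslash H}\Phi(h\ba(y))\Psi(h)dh=\int_\R\int_{H^-}\Phi(\bn(\beta)\ell\ba(y))U(\beta)\rho(\ell)\,d\ell\,d\beta.
\end{align*}
The map $\ell\mapsto\ba(y)^{-1}\ell\ba(y)$ fixes the diagonal entries and multiplies the lower left entry by $y\leq1$. So the right side differs from the integral in the lemma by $O(L\eta)$. By \eqref{Mixing}, the left side is $O(y^{1/5}LN^{3/2}\eta^{-2})$. We finish by taking $\eta=y^{1/15}$.
\end{proof}

\section{A Counting Lemma}

\begin{lemma}\label{CountingLemma}
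Let $R\geq1$, $\alpha\notin\MM(R,X)$ and $L,\Delta>0$. Then
\begin{align*}
\#\{1\leq m\leq L:\|m\alpha\|\leq\Delta\}\ll L\Delta+\frac LR+\frac{\Delta X}R.
\end{align*}
\end{lemma}

\begin{proof}
By Dirichlet's theorem there is a reduced fraction $r/q$ with $q\leq X/R$ and $|q\alpha-r|\leq R/X$. In particular $|\alpha-r/q|\leq q^{-2}$. Since $\alpha\notin\MM(R,X)$, we have $q>R$.

Among any $q$ consecutive integers $m$, there are $O(q\Delta+1)$ with $\|m\alpha\|\leq\Delta$. So the count is
\begin{align*}
\ll\Big(\frac Lq+1\Big)(q\Delta+1)=L\Delta+\frac Lq+q\Delta+1.
\end{align*}
The term $1$ is absorbed by the others unless $L<q/2$ and $\Delta<1/(2q)$. In that case the count is zero, since $\|m\alpha\|\geq1/q-m/q^2>1/(2q)$ for $1\leq m<q/2$. The lemma now follows from $R<q\leq X/R$.
\end{proof}

\end{document}
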